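\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{main}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fg}{\mathfrak g}
\newcommand{\sg}{\mathsf g}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}

\title{Higher rank rigidity for metrics without conjugate points}
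\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study metrics without conjugate points on a closed irreducible locally symmetric manifold of noncompact type and rank at least $2$. We prove that every such Finsler metric has the marked length spectrum of an invariant Finsler metric. If the factors of the universal cover are of complex type or are real hyperbolic spaces of odd dimension, we deduce that every such Riemannian metric is locally symmetric. This proves a conjecture of Spatzier for these manifolds, among them all compact quotients of $\mathrm{SL}(n,\C)/\mathrm{SU}(n)$, $n\ge3$.
\end{abstract}

\maketitle

\section{Introduction}

Two theorems from the 1980s express the rigidity of nonpositive curvature in higher rank.

\begin{theorem}[Cf. \cite{Ba}, \cite{BS}]\label{t:rank}
A closed Riemannian manifold of nonpositive curvature and rank at least $2$ with irreducible universal cover is locally symmetric.
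\end{theorem}

\begin{theorem}[Cf. \cite{BGS}, \cite{Eb}]\label{t:gromov}
On a closed irreducible locally symmetric manifold of noncompact type and rank at least $2$, every Riemannian metric of nonpositive curvature is locally symmetric.
\end{theorem}

Watkins \cite{Wa} extended Theorem \ref{t:rank} to manifolds without focal points. Wu \cite{Wu} extended it to Berwald spaces of nonpositive flag curvature, as evidence that the rigidity of the geodesic flow persists in wider geometric settings. All these proofs depend on convexity properties of the distance and on flat strips. Wu points to the lack of these tools as the obstacle for general Finsler metrics, and Ivanov and Lytchak \cite{IL} later showed that convexity of the distance forces a Finsler metric to be Berwald.

The weakest of the classical hypotheses is the absence of conjugate points. It says only that geodesics in the universal cover are minimizing, and some closed manifolds satisfy it although they carry no metric of nonpositive curvature \cite{OA}. Under this hypothesis Hopf \cite{Ho} in dimension $2$, and Burago and Ivanov \cite{BI1} in general, proved that a Riemannian torus is flat. Spatzier conjectured that Theorem \ref{t:gromov} also holds under this hypothesis alone; see the problem list \cite{BM}. To our knowledge the conjecture was open for every manifold to which it applies. We prove it for a large class.

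Throughout, $G$ is a connected semisimple Lie group with trivial center, no compact factors and real rank at least $2$. We let $X=G/K$ be its symmetric space and $\Gamma\subset G$ a torsion-free irreducible cocompact lattice, and we put $M=\Gamma\backslash X$. Every manifold in Theorem \ref{t:gromov} is finitely covered by such an $M$.

\begin{main}\label{m:riem}
Suppose that each simple factor of the Lie algebra of $G$ is either a complex Lie algebra or $\mathfrak{so}(2q-1,1)$ with $q\ge2$. Then every smooth Riemannian metric without conjugate points on $M$ is locally symmetric. More precisely, it is isometric, by a map homotopic to the identity, to the metric obtained by rescaling the irreducible factors of $X$.
\end{main}

The metric is not assumed to be close to the symmetric one, nor to satisfy any condition on its curvature or its Jacobi fields beyond the absence of conjugate points. For example, a compact quotient of $\mathrm{SL}(n,\C)/\mathrm{SU}(n)$, $n\ge3$, carries only one Riemannian metric without conjugate points, up to isometry and scale. The theorem also covers the irreducible compact quotients of $(\mathbb H^3)^k$, $k\ge2$.

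The main step holds for every $G$ and for all Finsler metrics, reversible or not. Let $\fa$ be a Cartan subspace with Weyl group $W$. Let $\kappa(x,y)\in\fa$ be the vector-valued distance in $X$, and $\lambda(\gamma)\in\fa$ the Jordan projection of $\gamma$. By a \emph{norm} we mean a convex, positively homogeneous function that is positive away from $0$.

\begin{main}\label{m:fins}
Let $F$ be a smooth Finsler metric without conjugate points on $M$, and let $d$ be the induced distance on $X$. There is a $W$-invariant norm $N$ on $\fa$ such that
\[
\frac{d(x,y)}{N(\kappa(x,y))}\longrightarrow1\quad\text{uniformly as } d(x,y)\to\infty .
\]
In particular, for every $\gamma\in\Gamma\setminus\{1\}$, all closed $F$-geodesics in the free homotopy class of $\gamma$ have length $N(\lambda(\gamma))$.
\end{main}

The function $N\circ\kappa$ is the distance of a $G$-invariant Finsler metric on $X$. Apart from smoothness, which we do not claim for $N$, these are the symmetric Berwald metrics that appear in \cite{Wu}. One cannot expect $F$ itself to be Berwald (Remark \ref{r:flex}). Both theorems fail in rank one, and for products of rank one manifolds, because negative curvature survives small perturbations.

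We do not prove Spatzier's conjecture for the other real forms, such as $\mathrm{SL}(n,\R)$ or products of copies of $\mathrm{SL}(2,\R)$. The restriction on $G$ is used only to obtain one inequality for harmonic maps, Proposition \ref{p:energy}.

Let us describe the proof. Let $N$ be the largest invariant norm with $N\circ\kappa\le d+C$; it is a weighted form of the joint spectrum of Breuillard and Sert \cite{BrS}. We form measures on $\Gamma$, in the manner of Bowen and Patterson, that strongly favor the elements for which this inequality is nearly an equality. Their limits are invariant measures for the Weyl chamber flow. An argument built on the work of Croke and Schroeder \cite{CS} shows that every point of a periodic flat lies under an $F$-axis. Together with a counting argument of Peierls type, this lets us change one end of a typical flat while keeping the other. The measure rigidity theorem of Einsiedler and Lindenstrauss \cite{EL2} then shows that the limit measure dominates a multiple of Haar measure, which forces near equality everywhere.

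For a Riemannian metric we go on to bound the energy of the harmonic map to $M$ in terms of $N$. The test maps are averages in the spirit of Besson, Courtois and Gallot \cite{BCG}. They take values in spaces of Hermitian forms on large representations, as in Donaldson's quantization of K\"ahler potentials \cite{Do}. An average over the Liouville measure, modeled on \cite{BI1}, finishes the proof.

Section 2 collects the facts about $G$ and $\Gamma$ that we need. In Section 3 we construct the norm $N$ and study axes. Section 4 contains the proofs of the two main theorems.

\section{Preliminaries on symmetric spaces and lattices}

\subsection{Cartan and Jordan projections}

We refer to \cite{BQ} for this subsection. Write $\fg=\fk\oplus\fp$, let $o\in X$ be the point fixed by $K$, and let $d_0$ be the distance of a $G$-invariant Riemannian metric $\sg_0$. Let $\fa\subset\fp$ be maximal abelian, with closed positive chamber $\fa^+$ and set of simple roots $\Pi$. Put $A=\exp\fa$, and let $Z=(Z\cap K)A$ be the centralizer of $A$. For $v\in\fa$, let $v^+$ be the point of $Wv$ in $\fa^+$.

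Define $\kappa(g)\in\fa^+$ by $g\in K\exp(\kappa(g))K$. Put $\kappa(go,g'o)=\kappa(g^{-1}g')$ and $\lambda(g)=\lim_j\kappa(g^j)/j$. Then $|\kappa(x,y)|=d_0(x,y)$ and
\[
|\kappa(x,y)-\kappa(x',y')|\le d_0(x,x')+d_0(y,y').
\]

For each $\alpha\in\Pi$ there is an irreducible real representation $(\rho_\alpha,V_\alpha)$ of $G$ whose highest restricted weight $\chi_\alpha$ has multiplicity one and is a positive multiple of the fundamental weight of $\alpha$. We give $V_\alpha$ a $K$-invariant inner product for which $\fp$ acts by symmetric operators. If $\sr$ denotes the spectral radius, then
\[
\log\|\rho_\alpha(g)\|=\chi_\alpha(\kappa(g)),\qquad \log\sr\rho_\alpha(g)=\chi_\alpha(\lambda(g)).
\]
The ratio of the two largest singular values of $\rho_\alpha(g)$ is $e^{\alpha(\kappa(g))}$. The ratio of the two largest moduli of its eigenvalues is $e^{\alpha(\lambda(g))}$.

A form $\varphi=\sum c_\alpha\chi_\alpha\in\fa^*$ is \emph{dominant} if all $c_\alpha\ge0$, and \emph{regular} if all $c_\alpha>0$. We write $\varphi\kappa$ and $\varphi\lambda$ for the compositions. For dominant $\varphi$ we have $\varphi(v)\le\varphi(v^+)$, and $\varphi\kappa(x,y)$ satisfies the triangle inequality. Moreover, $x\mapsto\varphi\kappa(x,gx)$ is convex along $\sg_0$-geodesics. Indeed, by the three lines theorem, $s\mapsto\log\|e^{-sP}Be^{sP}\|$ is convex for every symmetric matrix $P$ and every matrix $B\neq0$.

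\subsection{Loxodromic elements and their limits}

Put $\cF=G/Z$. This is the space of pairs of opposite flags, and a point $z=gZ$ determines the flat $\Sigma(z)=gAo$. An element $g\in G$ is \emph{loxodromic} if $\lambda(g)$ lies in the interior of $\fa^+$. Then $g\in g'(Z\cap K)\exp(\lambda(g))g'^{-1}$ for a unique coset $z(g)=g'Z$. The flat $\Sigma_g=\Sigma(z(g))$ is the set where $d_0(x,gx)$ is minimal. We have $\kappa(x,gx)=\lambda(g)$ on $\Sigma_g$, so for all $x\in X$,
\begin{equation}\label{e:near}
|\kappa(x,gx)-\lambda(g)|\le2d_0(x,\Sigma_g).
\end{equation}

Let $\overline G$ be the closure of $G$ in $\prod_\alpha\mathbb P(\operatorname{End}V_\alpha)$. It is compact, it contains $G$ as an open subset, and $G$ acts on it on both sides. We write its points as $b=(b_\alpha)$. By the formula for singular values, every $b\in\overline G\setminus G$ has a component of rank one.

Call $b$ loxodromic if each $b_\alpha$ has a simple eigenvalue of larger modulus than all the others. This is an open condition, and the top eigenlines and their invariant complements vary continuously with $b$. For $b\in G$ they encode the two flags that make up $z(b)$. Flag manifolds are compact, and two flags are opposite exactly when these lines and hyperplanes are transverse. Hence $z$ extends to a continuous map from the loxodromic points of $\overline G$ to $\cF$, equivariant under conjugation.

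Let $\cU$ be the set of loxodromic $b\in\overline G$ such that, for every $\alpha$, the top eigenvalue of $b_\alpha$ has at least twice the modulus of any other. This set is locally compact. Let $\cU^\circ\subset\cU$ be defined by the strict inequalities; it is open in $\overline G$.

\begin{lemma}\label{l:flat}
The map $z:\cU\to\cF$ is proper. For regular $\varphi$ there is $c_0>0$ such that for all $g\in G\cap\cU$ and $x\in X$,
\[
\varphi\kappa(x,gx)-\varphi\lambda(g)\ge c_0\,d_0(x,\Sigma_g)-1 .
\]
\end{lemma}

\begin{proof}
For loxodromic $b$ put $D(b)=\sum c_\alpha\log(\|b_\alpha\|/\sr b_\alpha)$. Each term is nonnegative, and $D(g)=\varphi\kappa(g)-\varphi\lambda(g)$ for $g\in G$. By continuity of eigenvalues, the sets $\{b\in\cU:D(b)\le C\}$ are closed in $\overline G$, hence compact. By \eqref{e:near} and continuity, $D(b)\le2|\varphi|\,d_0(o,\Sigma(z(b)))$. So $z$ is proper on $\cU$.

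By compactness there is $R_0$ such that $D(b)\le1$ implies $d_0(o,\Sigma(z(b)))<R_0$ for $b\in\cU$. After conjugating $g$, we see that the function $\varphi\kappa(x,gx)-\varphi\lambda(g)$ exceeds $1$ at distance $R_0$ from $\Sigma_g$. It is nonnegative and convex, and it vanishes on $\Sigma_g$. So the inequality holds with $c_0=1/R_0$.
\end{proof}

The lattice $\Gamma$ is Zariski dense. The theorem of Abels, Margulis and Soifer, applied to all the $\rho_\alpha$ at once, therefore gives the following.

\begin{lemma}[Cf. \cite{AMS}]\label{l:ams}
There are a finite set $S\subset\Gamma$ and $r_0>0$ such that for every $\gamma\in\Gamma$ some element $\widehat\gamma\in\gamma S$ satisfies $\widehat\gamma\in\cU$ and $d_0(o,\Sigma_{\widehat\gamma})\le r_0$.
\end{lemma}

By \eqref{e:near}, $|\lambda(\widehat\gamma)-\kappa(\gamma)|$ is bounded independently of $\gamma$.

Let $P_\alpha$ and $P^-_\alpha$ be the opposite maximal parabolic subgroups attached to $\alpha$. We view $G/P_\alpha$ as a set of lines in $V_\alpha$, and $G/P_\alpha^-$ as a set of hyperplanes.

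\begin{lemma}\label{l:moves}
Let $b\in\cU$, and suppose that $b_\alpha$ has rank one, with image $\xi$. Then $\{s\xi:s\in\Gamma,\ sb\in\cU^\circ\}$ is dense in $G/P_\alpha$.
\end{lemma}

\begin{proof}
For $z\in\cF$ and $\beta\in\Pi$, let $p_\beta(z)$ be the projection of $V_\beta$ onto the line of $z$ along the hyperplane of $z$. Since $V_\beta$ is irreducible, the analytic function $\tr(p_\beta(z)b_\beta)$ is not identically zero. So on an open dense subset of $\cF$ none of these functions vanishes.

The points $z(s)$ with $s\in\Gamma$ loxodromic are dense in $\cF$ (see \cite{Be} or \cite[\S8]{Mo}). If $z(s)$ lies in the open dense subset, then $s^jb$ converges to $(p_\beta(z(s))b_\beta)_\beta$. The components of this limit have rank one and nonzero trace. Thus $s^jb\in\cU^\circ$ for large $j$, and $s^j\xi$ converges to the attracting line of $\rho_\alpha(s)$.
\end{proof}

\subsection{The Weyl chamber flow}\label{s:flow}

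The group $A$ acts on the compact space $\Gamma\backslash G$ on the right. We write $h_\mu(a)$ for the entropy of $a\in A$ with respect to an invariant measure $\mu$.

\begin{theorem}[Einsiedler--Lindenstrauss, cf. \cite{EL2}]\label{t:EL}
Let $\mu$ be an $A$-invariant and $A$-ergodic probability measure of full support on $\Gamma\backslash G$. If $h_\mu(a)>0$ for some $a\in A$, then $\mu$ is the Haar measure.
\end{theorem}

Let us explain how this follows from \cite[Theorem 1.1]{EL2}. Let $\mathbf G$ be a $\mathbb Q$-almost simple group of real rank at least $2$. Consider a probability measure on an arithmetic quotient of $\mathbf G(\R)$ that is invariant and ergodic under a maximal $\R$-split torus. Suppose that it has positive entropy for some element of the torus, and that it is not carried by a closed orbit of a proper reductive $\mathbb Q$-subgroup. Then, by that theorem, it is invariant under a subgroup of finite index in $\mathbf G(\R)$.

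By Margulis' arithmeticity theorem \cite{Ma}, a finite index subgroup of $\Gamma$ is the projection of an arithmetic lattice in $\mathbf G(\R)^0=G\times G_c$, with $G_c$ compact. Lift $\mu$ to an $A$-ergodic measure, and average the lift over the finitely many components of the split torus. Suppose that the result is carried by a closed orbit of a reductive $\mathbb Q$-subgroup. Since $\mu$ has full support, the Lie algebra of this subgroup projects onto $\fg$, and so contains $\fg$. Being rational, it is the whole Lie algebra of $\mathbf G$. Thus the theorem applies, and it shows that $\mu$ is absolutely continuous with respect to Haar measure. The latter is $A$-ergodic, so the two coincide.

We need two more standard facts. Fix $\alpha\in\Pi$. Let $L=P_\alpha\cap P_\alpha^-$, and let $H$ be the unipotent radical of $P_\alpha^-$. Choose $a\ne1$ in $\exp\fa^+$ that is central in $L$. Then $a^jua^{-j}\to1$ as $j\to+\infty$ for every $u\in H$.
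\begin{enumerate}
\item[(D1)] For every $x\in\Gamma\backslash G$, the set $xHA$ is dense.
\item[(D2)] If an $a$-invariant probability measure has zero entropy, then there is a conull Borel set $Y$ such that $x\in Y$, $xu\in Y$ and $u\in H$ imply $u=1$.
\end{enumerate}
For (D1), let $B$ be a small neighborhood of $1$ in $P_\alpha$. The set $xHB$ is open, and $a$ is mixing by the Howe--Moore theorem. So $xHBa^j$ meets any given open set for large $j$, while $a^{-j}Ba^j$ stays small. Fact (D2) says that the leafwise measures along $H$ are trivial; see \cite[Theorems 6.3 and 7.6]{EL1}.

\section{Finsler metrics without conjugate points}

From now on $F$ is a smooth Finsler metric without conjugate points on $M$, in the sense of \cite{BCS}. On $X$, any two points are joined by a unique $F$-geodesic, and this geodesic is minimizing. The distance $d$ may be nonsymmetric. It is smooth off the diagonal and bi-Lipschitz equivalent to $d_0$. We put $\ell(\gamma)=\inf_xd(x,\gamma x)$.

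\subsection{The asymptotic norm}

For $\psi\in\fa^*$ let
\[
s_\psi(T)=\sup\{\psi(w\kappa(x,y)):\ w\in W,\ d(x,y)\le T\}.
\]
This quantity depends only on the dominant form in $W\psi$, and for that form we may take $w=1$. Subdividing geodesics shows that $s_\psi$ is subadditive. Hence
\begin{equation}\label{e:dual}
N^*(\psi):=\lim_{T\to\infty}\frac{s_\psi(T)}T=\inf_{T>0}\frac{s_\psi(T)}T .
\end{equation}
The function $N^*$ is a $W$-invariant norm on $\fa^*$. Let $N(v)=\max\{\psi(v):N^*(\psi)\le1\}$ be the dual norm.

\begin{lemma}\label{l:lower}
We have $N(\lambda(\gamma))\le\ell(\gamma)$ for all $\gamma\in\Gamma$. There is $C$ such that $N(\kappa(x,y))\le d(x,y)+C$ for all $x,y\in X$.
\end{lemma}

\begin{proof}
For every $x$ and $\psi$ we have $\psi\kappa(x,\gamma^jx)\le s_\psi(j\,d(x,\gamma x))$. Dividing by $j$ and letting $j\to\infty$ gives the first claim. By Lemma \ref{l:ams},
\[
N(\kappa(\gamma))\le N(\lambda(\widehat\gamma))+C\le d(o,\widehat\gamma o)+C\le d(o,\gamma o)+C'.
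\]
The second claim follows because $\Gamma$ is cocompact.
\end{proof}

To measure the failure of the opposite inequality, put
\[
\delta(v)=\sup_{g\in G}d(go,g\exp(v)o),\qquad v\in\fa .
\]
This function is $W$-invariant, subadditive and Lipschitz. So $\delta(Rv)/R$ converges as $R\to\infty$, uniformly for $|v|=1$, to a $W$-invariant norm $N_+(v)$. Thus
\begin{equation}\label{e:sandwich}
N(\kappa(x,y))-C\le d(x,y)\le N_+(\kappa(x,y))+o(d(x,y)).
\end{equation}
Main Theorem \ref{m:fins} amounts to the inequality $N_+\le N$.

\subsection{Axes and periodic flats}

The next lemma is due to Croke and Schroeder in the Riemannian case; see also \cite[\S2]{IK}.

\begin{lemma}[Cf. \cite{CS}]\label{l:CS}
Let $\gamma\in\Gamma\setminus\{1\}$, and let $\Lambda$ be its centralizer in $\Gamma$. The smooth function $d_\gamma(x)=d(x,\gamma x)$ descends to a proper function on $\Lambda\backslash X$. Its only critical value is $\ell(\gamma)$, and $\ell(\gamma)=\lim_jd(o,\gamma^jo)/j$.
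\end{lemma}

\begin{proof}
Suppose that $d_\gamma(x_i)$ is bounded. Write $x_i=\gamma_iy_i$ with $\gamma_i\in\Gamma$ and $y_i$ in a fixed compact set. The elements $\gamma_i^{-1}\gamma\gamma_i$ take finitely many values, so the $\gamma_i$ lie in finitely many cosets of $\Lambda$. This proves properness.

Let $x$ be a critical point. By the first variation formula and the injectivity of the Legendre transform, the geodesic from $x$ to $\gamma x$ extends to a $\gamma$-invariant geodesic. This geodesic is minimizing, so $d(x,\gamma^jx)=j\,d_\gamma(x)$. Hence $d_\gamma(x)=\lim_jd(o,\gamma^jo)/j$. This applies in particular to a point where $d_\gamma$ is minimal.
\end{proof}

The following proposition is our substitute for the flat strip lemma.

\begin{proposition}\label{p:axes}
Let $\gamma\in\Gamma$ be loxodromic, and let $\pi:X\to\Sigma_\gamma$ be the nearest point projection for $d_0$. For every $p\in\Sigma_\gamma$ there is $x\in X$ with $\pi(x)=p$ and $d(x,\gamma x)=\ell(\gamma)$.
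\end{proposition}

\begin{proof}
The group $\Lambda$ preserves $\Sigma_\gamma$, and $d_\gamma$ is bounded on $\Sigma_\gamma$. By Lemma \ref{l:CS}, $\Lambda\backslash\Sigma_\gamma$ is a closed manifold. The map $\pi$ induces a retraction of $\Lambda\backslash X$ onto it.

Let $\eps>0$. By Lemma \ref{l:CS}, the downward gradient flow of $d_\gamma$ carries $\Lambda\backslash\Sigma_\gamma$ into $\{d_\gamma\le\ell(\gamma)+\eps\}$ in finite time. Composing with $\pi$, we obtain a map of $\Lambda\backslash\Sigma_\gamma$ to itself that is homotopic to the identity. Such a map has nonzero degree modulo $2$, so it is onto. Thus the fiber of $\pi$ over $\Lambda p$ meets the compact set $\{d_\gamma\le\ell(\gamma)+\eps\}$ for every $\eps>0$. It therefore meets $\{d_\gamma=\ell(\gamma)\}$.
\end{proof}

The proposition gives no bound for the distance from $x$ to the flat. We shall obtain a statistical bound in Lemma \ref{l:tight}.

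\section{Higher rank rigidity}

In Subsections \ref{s:weights}--\ref{s:haar} we fix a regular form $\varphi$ with $N^*(\varphi)=1$. We introduce two parameters $t,T\ge1$. Constants denoted by $C,c,C_1,c_1,\dots$ depend on neither of them. Constants denoted by $C_t,c_t$ may depend on $t$, but not on $T$.

\subsection{Weights on the lattice}\label{s:weights}

Put
\[
\Delta(x,y)=d(x,y)-\varphi\kappa(x,y),\qquad E(\gamma)=\ell(\gamma)-\varphi\lambda(\gamma).
\]
By Lemma \ref{l:lower}, $E\ge0$. Note that $E$ is invariant under conjugation.

Fix a compact set $\mathcal C\subset G$ with $\Gamma\mathcal C=G$. Fix $r\ge r_0$ such that $d_0(o,go)\le r-1$ for all $g\in\mathcal C$, and let
\[
\cK=\{b\in\cU:\ d_0(o,\Sigma(z(b)))\le r\},\qquad\cA=\Gamma\cap\cK .
\]
The set $\cK$ is compact by Lemma \ref{l:flat}. Every compact subset of $\cU$ is covered by finitely many $\Gamma$-conjugates of $\cK$. By \eqref{e:near}, $|\kappa(\gamma)-\lambda(\gamma)|\le2r$ for $\gamma\in\cA$. For any $\gamma\in\Gamma$, the element $\widehat\gamma$ of Lemma \ref{l:ams} lies in $\cA$, and
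\begin{equation}\label{e:close}
E(\widehat\gamma)\le\Delta(o,\gamma o)+C,\qquad|\varphi\lambda(\widehat\gamma)-\varphi\kappa(\gamma)|\le C .
\end{equation}

The group $\Gamma$ grows at most exponentially, and $\varphi(v)\ge c|v|$ on $\fa^+$. So there is $\beta>1$ with $\#\{\gamma\in\cA:\varphi\lambda(\gamma)\le R\}\le Ce^{(\beta-1)R}$ for all $R\ge0$. Define
\[
w_T(\gamma)=\exp\big(-tE(\gamma)-\beta|\varphi\lambda(\gamma)-T|\big),\qquad\Theta_T=\sum_{\gamma\in\cA}w_T(\gamma)<\infty .
\]
Let $\nu_T$ be the probability measure on $\cA$ with weights $w_T/\Theta_T$.

\begin{lemma}\label{l:escape}
We have $\Theta_T\ge c_t>0$. In particular, for fixed $t$ and $\gamma$, $w_T(\gamma)/\Theta_T\to0$ as $T\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{e:dual}, $s_\varphi(T)\ge T$. So there is $\gamma\in\Gamma$ with $d(o,\gamma o)\le T+C$ and $\varphi\kappa(\gamma)\ge T-C$. By \eqref{e:close}, $E(\widehat\gamma)\le C$ and $T-C\le\varphi\lambda(\widehat\gamma)\le\ell(\widehat\gamma)\le T+C$. Hence $w_T(\widehat\gamma)\ge c_t$.
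\end{proof}

The next estimate says that an element is unlikely if it can be much improved by a change near the base point. Balls $B(o,R)$ refer to $d_0$.

\begin{lemma}\label{l:peierls}
For $R\ge0$ and $\sigma\in\R$, let $\mathcal B(R,\sigma)$ be the set of $\gamma\in\cA$ for which there are $x,y\in B(o,R)$ with $\Delta(y,\gamma x)\le E(\gamma)-\sigma$. Then
\[
\nu_T(\mathcal B(R,\sigma))\le C_t\,e^{C_1R-t\sigma}.
\]
\end{lemma}

\begin{proof}
Given such $\gamma,x,y$, choose $u,v\in\Gamma$ with $d_0(uo,y)\le r$ and $d_0(vo,x)\le r$. Let $\gamma'\in\cA$ be the element that Lemma \ref{l:ams} attaches to $u^{-1}\gamma v$. By \eqref{e:close},
\[
E(\gamma')\le E(\gamma)-\sigma+C,\qquad|\varphi\lambda(\gamma')-\varphi\lambda(\gamma)|\le2|\varphi|R+C .
\]
Therefore $w_T(\gamma)\le C_te^{2\beta|\varphi|R-t\sigma}w_T(\gamma')$. The element $\gamma$ is determined by $\gamma'$, $u$, $v$ and an element of $S$. So each $\gamma'$ comes from at most $Ce^{CR}$ elements $\gamma$. Summing over $\gamma$ proves the lemma.
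\end{proof}

Put $\tau(\gamma)=d(o,\gamma o)-\ell(\gamma)\ge0$. The following lemma is where Proposition \ref{p:axes} enters.

\begin{lemma}\label{l:tight}
There are $t_0,c_1>0$ such that for $t\ge t_0$ and all $R\ge0$,
\[
\nu_T\{\tau\ge R\}\le C_t\,e^{-c_1tR}.
\]
\end{lemma}

\begin{proof}
For $\gamma\in\cA$, let $x$ be given by Proposition \ref{p:axes} with $p=\pi(o)$. Let $j$ be the integer part of $d_0(x,\Sigma_\gamma)$. Then $x\in B(o,j+1+r)$. Since $d(x,\gamma x)=\ell(\gamma)$, we get $\tau(\gamma)\le C_2(j+1)$. By Lemma \ref{l:flat},
\[
\Delta(x,\gamma x)=\ell(\gamma)-\varphi\kappa(x,\gamma x)\le E(\gamma)-c_0j+1 .
\]
Thus $\gamma\in\mathcal B(j+1+r,\,c_0j-1)$. For $t\ge t_0:=\max(1,2C_1/c_0)$, this set has measure at most $C_te^{-c_0tj/2}$ by Lemma \ref{l:peierls}. Now sum over $j\ge R/C_2-1$.
\end{proof}

\subsection{The limit measure}

Fix $t\ge t_0$. Let $m_T$ be the measure on $\cU$ that gives mass $w_T(\gamma)/\Theta_T$ to each $\gamma\in\Gamma\cap\cU$. It is invariant under conjugation by $\Gamma$, and its restriction to $\cK$ is $\nu_T$. So the measures $m_T$ are uniformly bounded on each compact set.

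Along some sequence $T_i\to\infty$, they converge vaguely to a Radon measure $m$ on $\cU$. This measure is invariant under conjugation by $\Gamma$, and $m(\cK)\ge1$. By Lemma \ref{l:escape}, $m(G\cap\cU)=0$. We now show that $m$ is also quasi-invariant under left multiplication.

\begin{lemma}\label{l:qi}
If $Y\subset\cU$ is an $m$-null Borel set and $s\in\Gamma$, then the set $\{b\in\cU:\ sb\in Y\cap\cU^\circ\}$ is $m$-null.
\end{lemma}

\begin{proof}
Let $\cK_1\subset\cU$ and $\cK_2\subset\cU^\circ$ be compact, and let $\eps>0$. Conjugation by a fixed element changes $\tau$ by a bounded amount. So Lemma \ref{l:tight} gives an $R$ such that $m_T\{\gamma\in\cK_1:\tau(\gamma)>R\}\le\eps$ for all $T$.

Suppose that $\gamma\in\cK_1$, $s\gamma\in\cK_2$ and $\tau(\gamma)\le R$. By \eqref{e:near}, both $\lambda(\gamma)$ and $\lambda(s\gamma)$ lie within bounded distance of $\kappa(\gamma)$. Moreover,
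\[
\ell(s\gamma)\le d(o,so)+d(o,\gamma o)\le d(o,so)+\ell(\gamma)+R .
\]
Hence $w_T(\gamma)\le B\,w_T(s\gamma)$, where $B$ depends only on $t,s,R,\cK_1,\cK_2$.

Let $f_1$ on $\cU$ and $f_2$ on $\overline G$ be continuous functions with values in $[0,1]$, supported in $\cK_1$ and $\cK_2$ respectively. We have shown that
\[
\int f_1(b)f_2(sb)\,dm_T(b)\le\eps+B\int f_2\,dm_T .
\]
Both integrands are continuous with compact support in $\cU$, so the same inequality holds for $m$. Let $Y'$ be a compact subset of $Y$ in the interior of $\cK_2$, and let $f_2$ decrease to the indicator function of $Y'$. We obtain $\int_{s^{-1}Y'}f_1\,dm\le\eps$. Since $\eps$, $f_1$, $\cK_1$ and $\cK_2$ are arbitrary, the lemma follows by inner regularity.
\end{proof}

\subsection{A Haar component}\label{s:haar}

Let $m_\cF$ be a $G$-invariant Radon measure on $\cF$.

\begin{proposition}\label{p:haar}
There is $c_t>0$ such that $z_*m\ge c_t\,m_\cF$.
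\end{proposition}

\begin{proof}
The measure $m$ is carried by $\overline G\setminus G$. So for some $\alpha\in\Pi$ its restriction $m'$ to $\{\rank b_\alpha=1\}$ is nonzero. Since $z$ is proper, $z_*m'$ is a $\Gamma$-invariant Radon measure on $\cF=G/Z$. Combining it with Haar measure on $Z$, we get a measure $\widehat\mu$ on $G$ that is left $\Gamma$-invariant and right $Z$-invariant. It descends to a finite $Z$-invariant measure $\mu$ on $\Gamma\backslash G$, which we normalize. It suffices to prove that $\mu$ dominates a positive multiple of Haar measure.

Let $L,H,a$ be as in Subsection \ref{s:flow}. The space $G/L$ consists of the transverse pairs $(\eta,\xi)\in G/P_\alpha^-\times G/P_\alpha$. Let $q:\cF\to G/L$ be the projection. If $b\in\cU$ and $b_\alpha$ has rank one, then $qz(b)$ is the pair formed by the kernel and the image of $b_\alpha$. Call a Borel set $D\subset G/L$ \emph{conull} if $q^{-1}D$ is conull for $z_*m'$.

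\smallskip
\emph{Step 1. If $D$ is conull, then for $\widehat\mu$-almost every $g$ the set $\{u\in H:guL\in D\}$ is dense in $H$.}

Apply Lemma \ref{l:qi} to $Y=\{b\in\cU:\rank b_\alpha=1,\ qz(b)\notin D\}$ and to every $s\in\Gamma$. We find that for $m'$-almost every $b$, with $qz(b)=(\eta,\xi)$,
\[
(\eta,s\xi)=qz(sb)\in D\quad\text{whenever } s\in\Gamma \text{ and } sb\in\cU^\circ .
\]
By Lemma \ref{l:moves}, these points $s\xi$ are dense in $G/P_\alpha$. If $z(b)=gZ$, then $u\mapsto guL$ is a homeomorphism from $H$ onto the set of transverse pairs with first entry $\eta$. This proves Step 1.

\smallskip
\emph{Step 2. For $\mu$-almost every $x$, the orbit $xA$ is dense.}

Let $D$ be the set of cosets $gL$ such that $\Gamma ga^{-j_i}\to\Gamma g$ for some sequence $j_i\to+\infty$. This is well defined because $a$ is central in $L$, and $D$ is conull by Poincar\'e recurrence. Let $x=\Gamma g$, and let $u\in H$ satisfy $guL\in D$. Then $xua^{-j_i}\to xu$ for a suitable sequence, and the distance from $xua^{-j_i}$ to $xa^{-j_i}$ tends to $0$. So $xu\in\overline{xA}$. By Step 1, $xH\subset\overline{xA}$ for almost every $x$. Now apply (D1).

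\smallskip
\emph{Step 3. We have $h_\mu(a)>0$.}

Suppose that $h_\mu(a)=0$. For $l\in L$, the right translate $\mu l$ is $a$-invariant and also has zero entropy. Hence so does $\widetilde\mu=\int_L(\mu l)\,k(l)\,dl$, where $k$ is a positive probability density on $L$. Let $Y$ be the set given by (D2) for $\widetilde\mu$, and put
\[
D=\{gL:\ \Gamma gl\in Y\text{ for Haar-almost every }l\in L\}.
\]
By Fubini's theorem, $D$ is conull. By Step 1 there are $g\in G$ and $u\in H\setminus\{1\}$ with $gL\in D$ and $guL\in D$. For almost every $l$, the set $Y$ then contains both $\Gamma gl$ and $\Gamma gul=\Gamma gl\,(l^{-1}ul)$. This contradicts (D2).

\smallskip
Finally, decompose $\mu$ into $A$-ergodic components. By Step 2, almost all of them have full support. By Step 3, a set of components of positive measure have positive entropy for $a$. By Theorem \ref{t:EL}, these components are equal to Haar measure.
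\end{proof}

\subsection{The marked length spectrum}

The weights make it unlikely that a geodesic starts inefficiently, at an exponential rate that grows with $t$. On the other hand, Proposition \ref{p:haar} bounds the mass of small sets from below, at a rate that does not depend on $t$. We now compare the two rates.

\begin{proposition}\label{p:upper}
Let $\varphi$ be regular with $N^*(\varphi)=1$. Suppose that there is only one $v_0\in\fa$ with $N(v_0)\le1$ and $\varphi(v_0)=1$. Then $N_+(v_0)\le1$.
\end{proposition}

\begin{proof}
Fix $\eps\in(0,1)$, and let $R\ge1/\eps$ and $g\in\mathcal C$. Let $O_R$ be the open ball of radius $e^{-C_3R}$ about $1$ in $G$. We take $C_3$ so large that elements of $O_R$ move both $o$ and $\exp(Rv_0)o$ by at most $1$. The open set $gO_RZ\subset\cF$ has $m_\cF$-measure at least $ce^{-C_4R}$, and its preimage in $\cU$ lies in $\cK$. By Proposition \ref{p:haar},
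\begin{equation}\label{e:box}
\liminf_{i\to\infty}\ \nu_{T_i}\{\gamma:\ z(\gamma)\in gO_RZ\}\ge c_t\,e^{-C_4R}.
\end{equation}

Choose $C_5$ with $d_0\le C_5d$. We discard three sets of elements $\gamma$:
\begin{enumerate}
\item those with $\tau(\gamma)\ge\eps R$, of mass at most $C_te^{-c_1t\eps R}$;
\item those in $\mathcal B(C_5R,\eps R)$, of mass at most $C_te^{(C_1C_5-t\eps)R}$;
\item the finitely many with $d(o,\gamma o)\le R$, whose mass tends to $0$ as $i\to\infty$.
\end{enumerate}
Fix $t\ge t_0$ with $c_1t\eps>C_4$ and $t\eps>C_1C_5+C_4$. Then for all large $R$, independently of $g$, the bound \eqref{e:box} shows that some $\gamma\in\cA$ with $z(\gamma)\in gO_RZ$ is not discarded. The constants in the rest of the proof do not depend on $t$, $\eps$, $R$ or $g$.

Let $y$ be the point with $d(o,y)=R$ on the $F$-geodesic from $o$ to $\gamma o$. Since $\gamma$ is not in the first two sets,
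\[
d(y,\gamma o)<\ell(\gamma)-R+\eps R,\qquad\Delta(y,\gamma o)>E(\gamma)-\eps R .
\]
Subtracting, we obtain
\begin{equation}\label{e:progress}
\varphi\kappa(y,\gamma o)<\varphi\lambda(\gamma)-R+2\eps R .
\end{equation}
By Lemma \ref{l:lower}, $\varphi\kappa(\gamma o,\gamma y)=\varphi\kappa(o,y)\le R+C$. The triangle inequality then gives $\varphi\kappa(y,\gamma y)\le\varphi\lambda(\gamma)+C\eps R$. By Lemma \ref{l:flat}, $d_0(y,\Sigma_\gamma)\le C\eps R$.

Write $z(\gamma)=g'Z$ with $g'\in gO_R$. Then $y$ lies within $C\eps R$ of $g'\exp(v)o$ for some $v\in\fa$. Also $d_0(o,g'o)\le r$ and $\gamma g'o=g'\exp(\lambda(\gamma))o$. Hence
\[
\varphi\lambda(\gamma)-\varphi(v)\le\varphi\big((\lambda(\gamma)-v)^+\big)\le\varphi\kappa(y,\gamma o)+C\eps R .
\]
Together with \eqref{e:progress} and Lemma \ref{l:lower}, this gives
\[
\varphi(v)\ge(1-C\eps)R,\qquad N(v)\le N(\kappa(o,y))+C\eps R\le(1+C\eps)R .
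\]
By the uniqueness of $v_0$ and compactness, $|v/R-v_0|\le\omega(\eps)$, where $\omega(\eps)\to0$ as $\eps\to0$. By the choice of $O_R$, the point $g\exp(Rv_0)o$ lies within $C(\eps+\omega(\eps))R$ of $y$. Thus
\[
d(go,g\exp(Rv_0)o)\le\big(1+C\eps+C\omega(\eps)\big)R .
\]
This holds for all $g\in\mathcal C$, hence for all $g\in G$. Let $R\to\infty$, and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{m:fins}]
The uniqueness assumption in Proposition \ref{p:upper} says that the convex function $N^*$ is differentiable at $\varphi$. So it holds for a dense set of regular directions. For each of them, the dual norm of $N_+$ satisfies $N_+^*(\varphi)\ge\varphi(v_0)=N^*(\varphi)$. By continuity and $W$-invariance, $N_+^*\ge N^*$ everywhere, that is, $N_+\le N$. The first assertion now follows from \eqref{e:sandwich}.

By Lemma \ref{l:CS}, every closed geodesic in the class of $\gamma$ has length
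\[
\ell(\gamma)=\lim_j\frac{d(o,\gamma^jo)}j=\lim_j\frac{N(\kappa(\gamma^j))}j=N(\lambda(\gamma)).\qedhere
\]
\end{proof}

\begin{remark}\label{r:flex}
The metric $F$ need not be Berwald, as perturbations of the kind used in \cite{BI2} show. Compose the Hamiltonian of $\sg_0$ with a homogeneous symplectomorphism of $T^*M\setminus0$ that is $C^\infty$-close to the identity and is supported in a narrow cone over a small ball. This gives a Finsler metric $F$. The stable Lagrangian bundle of $\sg_0$ is carried to an invariant Lagrangian bundle that is still transverse to the fibers, so $F$ has no conjugate points.

Suppose that $F$ is Berwald. Its spray is then quadratic, and at each point it agrees with that of $\sg_0$ on an open set of directions. So the two metrics have the same connection. Parallel transport preserves both metrics, and they agree outside the ball, so they coincide. Thus any such perturbation that changes the metric is not Berwald.
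\end{remark}

\subsection{The energy of the harmonic map}

From now on $F$ is a Riemannian metric $\sg$, and $G$ is as in Main Theorem \ref{m:riem}. Write $X=X_1\times\dots\times X_k$ with $X_i$ irreducible of dimension $n_i$, and put $n=\sum n_i$. We decompose $\fg$, $\fp$, $\fa$ and forms $\psi=\sum\psi_i$ accordingly.

By the theorem of Eells and Sampson \cite{ES}, the identity is homotopic to a smooth harmonic map $f:(M,\sg)\to(M,\sg_0)$. It lifts to a $\Gamma$-equivariant map $(f_1,\dots,f_k):X\to X$. Put
\[
\cE_i=\frac1{\vol(M,\sg)}\int_M|df_i|^2\,d\vol_\sg ,
\]
where $|df_i|$ is the Hilbert--Schmidt norm. Since $\Gamma$ fixes no point of $X_i$, we have $\cE_i>0$. Energy is convex along geodesic homotopies, so $f_i$ has the least energy among all $\Gamma$-equivariant Lipschitz maps $X\to X_i$.

Call a nontrivial irreducible complex representation of $\fg_i$ \emph{admissible} if it remains irreducible under $\fk_i$. If $\fg_i$ is complex, then every nontrivial irreducible holomorphic representation is admissible. If $\fg_i=\mathfrak{so}(2q-1,1)$, then the representations of $\mathfrak{so}(2q,\C)$ with highest weights $(j,\dots,j)$, $j\ge1$, are admissible by the branching rule for $\mathfrak{so}(2q-1)\subset\mathfrak{so}(2q)$. Consequently, the highest restricted weights of admissible representations include a set that is closed under multiplication by positive integers and whose directions are dense in the dominant cone.

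We give each representation a Hermitian product for which $\fk_i$ acts by skew-adjoint operators and $\fp_i$ by self-adjoint operators.

\begin{lemma}\label{l:trace}
Let $(\rho,V)$ be an admissible representation of $\fg_i$, with highest restricted weight $\chi$. Then for all $P\in\fp_i$,
\[
\frac{\tr\rho(P)^2}{\dim V}\ge\frac{|\chi|^2|P|^2}{n_i}.
\]
\end{lemma}

\begin{proof}
Let $(P_j)$ be an orthonormal basis of $\fp_i$ that contains a basis of $\fa_i$. The operator $\sum\rho(P_j)^2$ commutes with $\fk_i$, so it is a scalar $c$. For a unit vector $v$ of restricted weight $\chi$ we get $c=\sum|\rho(P_j)v|^2\ge|\chi|^2$. Since $\fk_i$ acts irreducibly on $\fp_i$, the invariant form $\tr\rho(P)^2$ is a multiple of $|P|^2$. Summing over the basis shows that the multiple is $c\dim V/n_i$.
\end{proof}

\begin{proposition}\label{p:energy}
For every $\psi\in\fa^*$,
\[
\sum_i\frac{\cE_i}{n_i}\,|\psi_i|^2\le N^*(\psi)^2 .
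\]
\end{proposition}

\begin{proof}
Choose an admissible representation of each $\fg_i$, with highest restricted weight $\chi_i$. Let $(\rho,V)$ be their tensor product, and put $\chi=\sum\chi_i$. Let $\mathcal P$ be the space of positive definite Hermitian forms on $V$, with the Riemannian metric
\[
|B|_Q^2=\frac{\tr\big((Q^{-1}B)^2\big)}{4\dim V},\qquad B\in T_Q\mathcal P .
\]
This is a Hadamard manifold. The representation $\rho$ integrates to the universal cover of $G$, whose center acts by scalars of modulus one. So $G$ acts isometrically on $\mathcal P$.

The map $\iota:X\to\mathcal P$ given by $\iota(go)=|\rho(g)^{-1}\cdot|^2$ is an equivariant totally geodesic embedding. The operators of different factors are traceless and act on different tensor factors. So Lemma \ref{l:trace} gives, for $P=\sum P_i\in\fp$,
\begin{equation}\label{e:iota}
|d\iota(P)|^2=\frac{\tr\rho(P)^2}{\dim V}\ge\sum_i\frac{|\chi_i|^2|P_i|^2}{n_i}.
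\end{equation}
We have $\|\rho(g)\|=e^{\chi\kappa(g)}$. By Lemma \ref{l:lower} and the symmetry of $d$, it follows that, as Hermitian forms,
\[
\iota(y)\le e^{2\chi\kappa(y,x)}\iota(x)\le C_\chi\,e^{2N^*(\chi)d(x,y)}\iota(x).
\]
Let $h$ be the volume entropy of $\sg$, and put $\sigma=2N^*(\chi)+h+1$. Then
\[
Q(x)=\int_Xe^{-\sigma d(x,y)}\iota(y)\,d\vol_\sg(y)
\]
converges and defines a $\Gamma$-equivariant $C^1$ map $Q:X\to\mathcal P$.

Fix $x$ and a $\sg$-orthonormal basis $e_1,\dots,e_n$ of $T_xX$. Use a $Q(x)$-orthonormal basis of $V$ to write forms as matrices. Then $d\Omega(y)=e^{-\sigma d(x,y)}\iota(y)\,d\vol_\sg(y)$ is a measure with values in positive matrices, and its total mass is $I$. Let $u_j(y)$ be the derivative of $d(\cdot,y)$ along $e_j$. Then $\sum_ju_j(y)^2=1$ for $y\ne x$, and
\[
B_j:=dQ(e_j)=-\sigma\int u_j\,d\Omega .
\]
As in Kadison's inequality,
\[
0\le\int(\sigma u_j+B_j)\,d\Omega\,(\sigma u_j+B_j)=\sigma^2\int u_j^2\,d\Omega-B_j^2 .
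\]
Summing over $j$ gives $\sum B_j^2\le\sigma^2I$. Taking traces, we get $|dQ|^2\le\sigma^2/4$.

The nearest point projection of $\mathcal P$ onto $\iota(X)$ is $G$-equivariant and $1$-Lipschitz. Composing $Q$ with this projection and with $\iota^{-1}$, we obtain a $\Gamma$-equivariant Lipschitz map $f':X\to X$. By \eqref{e:iota}, it satisfies $\sum_i|\chi_i|^2|df'_i|^2/n_i\le\sigma^2/4$. Since each $f_i$ minimizes energy,
\[
\sum_i\frac{\cE_i}{n_i}\,|\chi_i|^2\le\Big(N^*(\chi)+\frac{h+1}2\Big)^2 .
\]
Replace $\chi$ by $j\chi$, divide by $j^2$, and let $j\to\infty$. This proves the proposition for a dense set of dominant directions. The general case follows by continuity and $W$-invariance.
\end{proof}

\subsection{Classification}

\begin{proof}[Proof of Main Theorem \ref{m:riem}]
Let $\sg_1$ be the invariant metric on $X$ obtained by multiplying the metric of $X_i$ by $n_i/\cE_i$. Let $d_1$ be its distance, and let $|\cdot|_1$ denote the corresponding norms. Then
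\begin{equation}\label{e:mean}
\frac1{\vol(M,\sg)}\int_M|df|_1^2\,d\vol_\sg=\sum_in_i=n .
\end{equation}
Proposition \ref{p:energy} says exactly that $|\psi|_1\le N^*(\psi)$ for all $\psi\in\fa^*$. By duality, $N(v)\le|v|_1$ for all $v\in\fa$. So Main Theorem \ref{m:fins} gives
\[
d(x,y)\le d_1(x,y)+o(d(x,y))\quad\text{uniformly on }X .
\]

Let $c$ be a unit speed $\sg$-geodesic in $X$. It is minimizing, and the lift of $f$ stays at bounded distance from the identity. Hence, uniformly in $c$,
\[
T=d(c(0),c(T))\le\int_0^T|df(\dot c(s))|_1\,ds+o(T).
\]
Let $\mathcal L$ be the Liouville probability measure on the unit tangent bundle of $(M,\sg)$. Integrate the last inequality over $\dot c(0)$ with respect to $\mathcal L$. Since $\mathcal L$ is invariant under the geodesic flow, letting $T\to\infty$ gives
\[
\int|df(v)|_1\,d\mathcal L(v)\ge1 .
\]
On the other hand, the mean of $|df(v)|_1^2$ over a unit sphere is $|df|_1^2/n$. By \eqref{e:mean},
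\[
\int|df(v)|_1^2\,d\mathcal L(v)=1 .
\]
It follows that $\int(|df(v)|_1-1)^2\,d\mathcal L\le0$, so $|df(v)|_1=1$ for every unit vector $v$. Thus $f:(M,\sg)\to(M,\sg_1)$ is a local isometry, and hence a covering map. As it is homotopic to the identity, it is an isometry.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMS}
H. Abels, G. A. Margulis and G. A. Soifer, \emph{Semigroups containing proximal linear maps}, Israel J. Math. 91 (1995): 1--30.

\bibitem{Ba}
W. Ballmann, \emph{Nonpositively curved manifolds of higher rank}, Ann. of Math. 122 (1985): 597--609.

\bibitem{BGS}
W. Ballmann, M. Gromov and V. Schroeder, \emph{Manifolds of Nonpositive Curvature}, Progress in Mathematics 61, Birkh\"auser, 1985.

\bibitem{BCS}
D. Bao, S.-S. Chern and Z. Shen, \emph{An Introduction to Riemann--Finsler Geometry}, Graduate Texts in Mathematics 200, Springer, 2000.

\bibitem{Be}
Y. Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997): 1--47.

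\bibitem{BQ}
Y. Benoist and J.-F. Quint, \emph{Random Walks on Reductive Groups}, Springer, 2016.

\bibitem{BCG}
G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995): 731--799.

\bibitem{BrS}
E. Breuillard and C. Sert, \emph{The joint spectrum}, J. London Math. Soc. 103 (2021): 943--990.

\bibitem{BI1}
D. Burago and S. Ivanov, \emph{Riemannian tori without conjugate points are flat}, Geom. Funct. Anal. 4 (1994): 259--269.

\bibitem{BI2}
D. Burago and S. Ivanov, \emph{Boundary distance, lens maps and entropy of geodesic flows of Finsler metrics}, Geom. Topol. 20 (2016): 469--490.

\bibitem{BM}
K. Burns and V. S. Matveev, \emph{Open problems and questions about geodesics}, Ergodic Theory Dynam. Systems 41 (2021): 641--684.

\bibitem{BS}
K. Burns and R. Spatzier, \emph{Manifolds of nonpositive curvature and their buildings}, Publ. Math. IH\'ES 65 (1987): 35--59.

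\bibitem{CS}
C. Croke and V. Schroeder, \emph{The fundamental group of compact manifolds without conjugate points}, Comment. Math. Helv. 61 (1986): 161--175.

\bibitem{Do}
S. K. Donaldson, \emph{Scalar curvature and projective embeddings, I}, J. Differential Geom. 59 (2001): 479--522.

\bibitem{Eb}
P. Eberlein, \emph{Rigidity of lattices of non-positive curvature}, Ergodic Theory Dynam. Systems 3 (1983): 47--85.

\bibitem{ES}
J. Eells and J. H. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. 86 (1964): 109--160.

\bibitem{EL1}
M. Einsiedler and E. Lindenstrauss, \emph{Diagonal actions on locally homogeneous spaces}, in: Homogeneous Flows, Moduli Spaces and Arithmetic, Clay Math. Proc. 10 (2010): 155--241.

\bibitem{EL2}
M. Einsiedler and E. Lindenstrauss, \emph{On measures invariant under tori on quotients of semisimple groups}, Ann. of Math. 181 (2015): 993--1031.

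\bibitem{Ho}
E. Hopf, \emph{Closed surfaces without conjugate points}, Proc. Nat. Acad. Sci. U.S.A. 34 (1948): 47--51.

\bibitem{IK}
S. Ivanov and V. Kapovitch, \emph{Manifolds without conjugate points and their fundamental groups}, J. Differential Geom. 96 (2014): 223--240.

\bibitem{IL}
S. Ivanov and A. Lytchak, \emph{Rigidity of Busemann convex Finsler metrics}, Comment. Math. Helv. 94 (2019): 855--868.

\bibitem{Ma}
G. A. Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem{Mo}
G. D. Mostow, \emph{Strong Rigidity of Locally Symmetric Spaces}, Annals of Mathematics Studies 78, Princeton University Press, 1973.

\bibitem{OA}
OpenAI, \emph{A three-manifold without conjugate points and without a nonpositively curved metric}, preprint (2026), github.com/openai/math.

\bibitem{Wa}
J. Watkins, \emph{The higher rank rigidity theorem for manifolds with no focal points}, preprint version on arXiv (2011).

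\bibitem{Wu}
W. Wu, \emph{Higher rank rigidity for Berwald spaces}, arXiv:1510.04476.

\end{thebibliography}
\end{document}
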